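\documentclass[11pt]{amsart}

\usepackage{amssymb}

\def\Z{\mathbb{Z}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\s{\sigma}
\def\G{\Gamma}
\def\ol{\overline}
\def\Fix{\mathrm{Fix}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\title{Conjugator length in hyperbolic-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the conjugator length function of $K\rtimes\Z$ is linear
whenever $K$ is a virtually torsion-free hyperbolic group. For $K$ free
this answers a question of Bridson, Riley and Sale. In particular all these
groups have a solvable conjugacy problem, whatever the number of ends of $K$.
\end{abstract}

\maketitle

\section*{Introduction}

Dehn's conjugacy problem asks for an algorithm which recognizes the pairs of
conjugate elements in a finitely generated group. Its quantitative form asks
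how long a conjugating element has to be. When the word problem is solvable,
any recursive bound on this length solves the conjugacy problem.

Let $G$ be a group with a finite generating set, and write $|g|$ for word
length. We say that $G$ has {\sl linear conjugator length} if there is a
constant $C$ such that for any two conjugate elements $u,v$ there exists
$c\in G$ with
$$u=cvc^{-1}\qquad\text{and}\qquad |c|\le C(|u|+|v|+1).$$
This does not depend on the generating set. Hyperbolic groups have this
property (\cite{lys}, \cite[III.$\Gamma$.2]{bh}). By a
{\sl hyperbolic-by-cyclic group} we mean a semidirect product $K\rtimes\Z$
with $K$ hyperbolic; it is {\sl free-by-cyclic} when $K$ is free of finite
rank.

The conjugacy problem in free-by-cyclic groups was solved by Bogopolski,
Martino, Maslakova and Ventura \cite{bmmv}, and again by Bridson and Groves
\cite{bg}. Martino \cite{martino} has recently solved it in cyclic extensions
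of one-ended hyperbolic groups. Less is known about lengths. Bridson, Riley and
Sale obtained a linear bound for one family of free-by-cyclic groups
\cite{brs1}. They ask whether a linear bound holds for all of them
\cite[Open problem 4.16]{brs2}, and they observe that relative hyperbolicity
reduces the question to automorphisms of polynomial growth. For the related
class of graph manifold groups, Behrstock and Dru\c tu \cite{bd} gave a
quadratic bound.

An automorphism of polynomial growth takes a simple form after it has been
raised to a power. So one understands a subgroup of finite index first, and
then has to climb back to the whole group. Pr\'eaux \cite{preaux} met the same
difficulty with non-orientable 3-manifolds and their orientation covers. His
idea is that an element conjugating $v$ to $u$ also conjugates $v^2$ to $u^2$,
and therefore lies in a known coset of the centralizer of $v^2$. He then treats
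separately cyclic centralizers, centralizers $\Z\oplus\Z$, Seifert pieces, and
elements of order two. We follow this plan with a control on lengths at each
step. The main new ingredient is a uniform estimate on the rate at which the
powers of two distinct elements move apart, property (D) of \S 4.

\section{Statement of the result}

Our main result is the following.

\begin{thm}\label{main}
Let $K$ be a virtually torsion-free hyperbolic group and $\phi$ any
automorphism of $K$. Then $K\rtimes_\phi\Z$ has linear conjugator length.
\end{thm}

It contains the answer to the question quoted above.

\begin{thm}\label{free}
Every free-by-cyclic group has linear conjugator length. Its conjugacy problem
lies in NP.
\end{thm}

It also gives decision results with no hypothesis on the ends of $K$. The
second and third problems below are the twisted conjugacy problem and the orbit
problem for $\phi$ (cf. \cite{bmv}).

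\begin{thm}\label{decision}
Let $K$ and $\phi$ be as in Theorem \ref{main}. There are algorithms which
decide:
\begin{enumerate}
\item[(i)] whether two elements of $K\rtimes_\phi\Z$ are conjugate;
\item[(ii)] given $x,y\in K$, whether $y=\phi(g)^{-1}xg$ for some $g\in K$;
\item[(iii)] given $x,y\in K$, whether $y$ is conjugate in $K$ to $\phi^k(x)$
for some $k\in\Z$.
\end{enumerate}
In {\rm(iii)}, if some $k$ exists then one exists with
$|k|\le C(|x|+|y|+1)$, where $C$ depends only on $K$ and $\phi$.
\end{thm}

In topological terms Theorem \ref{main} reads as follows.

\begin{thm}\label{topo}
Let $M$ be a finite simplicial complex whose fundamental group is as in
Theorem \ref{main}, for instance a triangulated mapping torus of a homotopy
equivalence of a finite connected graph. There is a constant $C$ such that any
two freely homotopic edge loops of length at most $n$ are joined by a homotopy
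during which the base point follows a path of length at most $C(n+1)$.
\end{thm}

The constants and the algorithms depend on $K$ and $\phi$, and we do not claim
that they can be computed from these data. We do not treat hyperbolic groups
which are not virtually torsion-free.

\section{Some estimates in finite extensions}

We write $A\lesssim B$ when $A\le C(B+1)$ for a constant $C$ which depends only
on the ambient group and on choices made once and for all. When a number $n$
has been fixed in a proof, an element is {\sl short} if its length is
$\lesssim n$. The centralizer of $z$ in $G$ is denoted by $Z_G(z)$. The trivial
group counts as cyclic.

We consider four properties of a finitely generated torsion-free group $H$.
\begin{enumerate}
\item[(L)] $H$ has linear conjugator length.
\item[(U)] If $a^k=b^k$ with $k\neq0$, then $a=b$.
\item[(R)] $|s|\lesssim|s^k|$ for all $s\in H$ and $k\ge1$, with a constant
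independent of $k$.
\item[(C)] There is a finite set $\mathcal Z\subset H$ such that each $z\ne1$
satisfies one of the following: either $Z_H(z)$ is free abelian of rank at most
$2$, or $z=ga^kg^{-1}$ with $a\in\mathcal Z$ and $|g|\lesssim|z|$. Moreover, for
$a\in\mathcal Z$ the group $Z_H(a)$ is finitely generated and undistorted, and
$Z_H(a)/\langle a\rangle$ is hyperbolic.
\end{enumerate}

Property (L) alone cannot be expected to pass to finite extensions, since even
the solvability of the conjugacy problem does not \cite{cm}. The next two lemmas
are quantitative forms of arguments of Pr\'eaux \cite[\S 2 and \S 4]{preaux}.

\begin{lem}\label{coset}
Let $H$ be a normal subgroup of finite index in $G$ which satisfies {\rm(L)}.
If $x,y\in H$ and $x=cyc^{-1}$ with $c\in G$, then $x=c'yc'^{-1}$ for some
$c'\in Hc$ with $|c'|\lesssim|x|+|y|$.
\end{lem}

\noindent{\sl Proof.} Take $r\in Hc$ in a fixed finite set of coset
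representatives, and apply (L) to $x$ and $ryr^{-1}$, which are conjugate in
$H$.\hfill$\square$

\begin{lem}\label{extension}
Let $H$ be a normal subgroup of finite index $m$ in $G$ which satisfies
{\rm(L), (U), (R)} and {\rm(C)}. Then any two conjugate elements $u,v\in G$ of
infinite order are conjugate by an element of length $\lesssim|u|+|v|$.
\end{lem}

\noindent{\sl Proof.} Put $n=|u|+|v|$ and let $u=cvc^{-1}$. Apply Lemma
\ref{coset} to $u^m=cv^mc^{-1}$, and replace $v$ by $c'vc'^{-1}$ and $c$ by
$cc'^{-1}$. We are reduced to the situation
$$u^m=v^m=z\ne1,\qquad u=cvc^{-1},\qquad c\in Z_H(z).$$

Suppose first that $Z_H(z)$ is free abelian of rank at most 2. Conjugation by
$v$ induces on it an automorphism $\iota$ of finite order which fixes $z$, and
$uv^{-1}=c\,\iota(c)^{-1}$. If $\iota$ is the identity then $u=v$. Otherwise the
rank is 2 and $\iota$ is an involution whose fixed subgroup is generated by a
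root $z_0$ of $z$. By (R), $z_0$ is short. The element $c\,\iota(c)$ is a power
of $z_0$. As $z_0$ commutes with $v$, we may multiply $c$ by a power of $z_0$ so
that $c\,\iota(c)\in\{1,z_0\}$. Then $c^2=uv^{-1}\cdot c\,\iota(c)$ is short, and
so is $c$, by (R).

In the other case, after conjugating everything by a short element, we have
$z=a^k$ with $a\in\mathcal Z$. By (U) and the normality of $H$, any element of
$G$ which commutes with $z$ commutes with $a$. So $u,v,c$ lie in $Z_G(a)$. This
group contains $Z_H(a)$ with finite index; hence it is undistorted and
$Z_G(a)/\langle a\rangle$ is hyperbolic. The images of $u$ and $v$ in this
quotient are conjugate by a short element. Lifting it, we find a short
$c_1\in Z_G(a)$ and an integer $l$ with $u=c_1vc_1^{-1}a^l$. Taking $m$-th
powers gives $z=za^{lm}$, so $l=0$.\hfill$\square$

\section{Some estimates in the fibre}

In a torsion-free hyperbolic group, non-trivial elements have infinite cyclic
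centralizers. Two such elements commute as soon as some non-trivial powers of
them do, and in that case they have a common non-trivial power. We need the
following uniform versions of standard estimates.

\begin{lem}\label{hyp}
Let $K$ be a torsion-free hyperbolic group.
\begin{enumerate}
\item[(i)] For $\a\ne1$ and $k\ne0$ one has $|k|+|\a|\lesssim|\a^k|$.
\item[(ii)] If $\a$ and $\b$ do not commute, then
$|p|\lesssim|\a^p\b^q|+|\a|+|\b|$ for all $p,q\in\Z$.
\end{enumerate}
The constants depend only on $K$.
\end{lem}

\noindent{\sl Proof.} Let $\tau$ denote stable length. There is an integer $N$
such that for every $\a\ne1$ the element $\a^N$ translates a bi-infinite
geodesic $L_\a$ of the Cayley graph (\cite{delzant}; see also
\cite[III.$\Gamma$.3.17]{bh}). Replacing $N$ by a multiple, we may suppose that
$N\tau(\a)$ is always large compared with the hyperbolicity constant. Then
$$|\a^{kN}|=2d(1,L_\a)+|k|N\tau(\a)+O(1)\qquad(k\neq0),$$
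and $\a$ moves the points of $L_\a$ by at most $\tau(\a)+O(1)$. Since
$|\a^{kN}|\le N|\a^k|$, this gives (i).

For (ii), rounding $p$ and $q$ to multiples of $N$ changes $|\a^p\b^q|$ by at
most $N(|\a|+|\b|)$. So we may suppose that $\a$ and $\b$ themselves translate
geodesics $L_\a$ and $L_\b$. After changing signs, we must show that
$p\lesssim n$, where $p,q\ge0$ and $n=|\a^{-p}\b^q|+|\a|+|\b|$. Both lines pass
within $O(n)$ of $1$, and both pass within $O(n)$ of $\a^p$. By thinness of
quadrilaterals they contain equally oriented segments of length
$D\ge p\tau(\a)-O(n)$ which stay at distance $O(1)$ from each other.

If $D\ge M\tau(\a)+\tau(\b)$, the commutators $\a^{-i}\b^{-1}\a^i\b$, for
$0\le i\le M$, move the initial point of these segments by an amount which is
bounded independently of $M$. For a suitable $M$, depending only on $K$, two of
them must then coincide, so that $\b$ commutes with a non-trivial power of $\a$.
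This is excluded. Hence $D\lesssim n$, and $p\lesssim n$.\hfill$\square$\medskip

A {\sl suspension} is a group $G$ with an epimorphism $h:G\to\Z$, the
{\sl height}, whose kernel $K$, the {\sl fibre}, is hyperbolic. Choose $t$ of
height 1 and generate $G$ by $t$ and a finite generating set of $K$. Then
$|h(g)|\le|g|$. Each level $h^{-1}(j)$ carries the metric
$d_K(g,g')=|g^{-1}g'|_K$, for which it is isometric to $K$. Left multiplication
by an element of $K$ is an isometry of each level. Right multiplication by $t$
maps each level to the next one, with a bi-Lipschitz constant independent of $j$.

We use the following construction of Mitra \cite{mitra}. Let
$Y_j\subset h^{-1}(j)$, $j\in\Z$, be non-empty uniformly quasiconvex sets such
that the Hausdorff distances between $Y_jt$ and $Y_{j+1}$ are uniformly bounded.
Let $\rho(g)$ be a point of $Y_{h(g)}$ which is $d_K$-nearest to $g$. In a
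hyperbolic space, nearest point projections to quasiconvex sets are coarsely
Lipschitz and coarsely commute with quasi-isometries. So there is a constant
$\kappa$, depending only on $G$, $t$ and the two uniform bounds, such that
\begin{equation}\label{retraction}
d_K\big(\rho(gs),\rho(g)\big)\le\kappa,\qquad
d_K\big(\rho(gt),\rho(g)t\big)\le\kappa
\end{equation}
for all $g\in G$ and all generators $s$ of $K$.

\begin{lem}\label{undistorted}
If a quasiconvex subgroup $Q$ of $K$ is normalized by an element $t$ of height
$1$, then $Q\rtimes\langle t\rangle$ is undistorted in $G$.
\end{lem}

\noindent{\sl Proof.} Take $Y_j=t^jQ$. By (\ref{retraction}), $\rho$ sends an
edge path between two elements of $Q\rtimes\langle t\rangle$ to a sequence in
this subgroup with the same endpoints, whose successive quotients lie in a fixed
finite set.\hfill$\square$

\begin{lem}\label{torsion}
In any suspension $G$, two conjugate elements $u,v$ of finite order are
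conjugate by an element of length $\lesssim|u|+|v|$.
\end{lem}

\noindent{\sl Proof.} It suffices to find $\mu$ with $|\mu|\lesssim|u|$ such
that $\mu^{-1}u\mu$ lies in a finite set independent of $u$. Indeed the same
then holds for $v$, and finitely many conjugating elements account for all
conjugacies within that set. All bounds in this proof are independent of $u$.

The element $u$ lies in $K$. Let $Y_j$ be the vertex set of a geodesic from
$t^j$ to $ut^j$ in the level $j$, and let $\mu_j$ be a vertex nearest to its
midpoint. By stability of quasi-geodesics, (\ref{retraction}) applies to these
sets. An isometry of a hyperbolic space which has bounded orbits moves the
midpoint between a point and its image by a bounded amount
\cite[Ch.~9]{cdp}. So $|\mu_j^{-1}u\mu_j|_K$ is bounded.

It follows that $u$ moves $\mu_jt$ by a bounded amount. Thus $\mu_jt$ is almost
equidistant from $t^{j+1}$ and $ut^{j+1}$. It is also close to $Y_{j+1}$, so it
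is close to $\mu_{j+1}$. Consequently right multiplication by $t$ carries each
of the two halves of $Y_j$ to within bounded Hausdorff distance of the
corresponding half of $Y_{j+1}$.

Now follow a geodesic of $G$ from $1$ to $u$. The point $\rho(1)=1$ lies in a
first half and $\rho(u)=u$ lies in a second half. So there are consecutive
vertices $g,g'$ with $\rho(g)$ in a first half and $\rho(g')$ in a second half.
By (\ref{retraction}) and the previous paragraph, $\rho(g')$ is $d_K$-close to
both halves of $Y_j$, where $j=h(g')$. Hence it is close to $\mu_j$. Finally
(\ref{retraction}) gives $|\rho(g')|\lesssim|u|$, and we take
$\mu=\mu_j$.\hfill$\square$

\section{Roots and centralizers in tame suspensions}

In this section $\G$ is a suspension whose fibre $K$ is torsion-free. Actions on
trees are simplicial, without inversions, and have finitely many orbits. The
stabilizer of a vertex or an edge $x$ is $\G_x$, and $K_x=K\cap\G_x$.

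The class of {\sl tame} suspensions is the smallest class which contains the
following three kinds.
\begin{enumerate}
\item[(0)] {\sl Products.} $\G=K\times\langle t\rangle$ with $h(t)=1$.
\item[(1)] {\sl Free type.} $\G$ acts on a tree $T$, each edge stabilizer is
generated by an element of height 1, and each vertex stabilizer, with the
restriction of $h$, is a tame suspension.
\item[(2)] {\sl Twist type.} $\G$ acts on a bipartite tree $T$ with at least one
edge, preserving the colours black and white, and each vertex stabilizer, with
the restriction of $h$, is a product. The groups $K_x$ are infinite cyclic when
$x$ is an edge or a black vertex. When $w$ is white, $K_w$ is non-elementary,
and $K_e\cap K_{e'}=1$ for any two distinct edges $e,e'$ at $w$.
\end{enumerate}

In types (1) and (2), $K$ has finitely many orbits in $T$ and cyclic edge
stabilizers. So the groups $K_x$ are quasiconvex in $K$
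\cite[\S 1]{bowditch}, and the groups $\G_x$ are undistorted in $\G$ by Lemma
\ref{undistorted}.

In type (2), write $\G_w=K_w\times\langle t_w\rangle$ with $h(t_w)=1$ for a white
vertex $w$. An edge $e$ at $w$ is determined by $K_e$, so $t_w$ fixes all the
edges at $w$. Let $\g_e$ be a generator of $K_e$. An element of $K_w$ which
commutes with $\g_e$ fixes $e$, for the same reason. Black vertices have finite
valence, and white vertices have infinite valence.

\begin{thm}\label{tame}
A tame suspension satisfies {\rm(L), (U), (R)} and {\rm(C)}.
\end{thm}

\noindent{\bf Proof of Theorem \ref{tame}.} We shall prove (L) and (R) by
induction on the construction of $\G$, together with the two following
properties.
\begin{enumerate}
\item[(D)] If $a\ne b$ and $h(a)=h(b)$, then
$|j|\lesssim|a^{-j}b^j|+|a|+|b|$ for all $j\in\Z$. The constant does not depend
on $a$ and $b$.
\item[(Z)] There is a finite set $\mathcal Z$ of elements of height 1 such that
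every $z$ with $Z_K(z)$ non-cyclic is conjugate to a power of an element of
$\mathcal Z$.
\end{enumerate}

Let us see why this suffices. If $a^k=b^k$ with $k\ne0$, then $h(a)=h(b)$ and
$a^{-j}b^j=1$ for infinitely many $j$; so (D) implies (U). Next let $z\ne1$. If
$Z_K(z)$ is cyclic, then $Z_\G(z)$ is $\Z$, $\Z\oplus\Z$ or the Klein bottle
group, and (U) excludes the last one. Otherwise $z$ is conjugate to $a^{h(z)}$
with $a\in\mathcal Z$, and by (L) the conjugating element can be taken of length
$\lesssim|z|$. We have $Z_\G(a)=Z_K(a)\times\langle a\rangle$. The fixed subgroup
of an automorphism of a hyperbolic group is quasiconvex \cite{neumann}. So
$Z_K(a)$ is hyperbolic and $Z_\G(a)$ is undistorted, by Lemma
\ref{undistorted}. This gives (C).\smallskip

Suppose first that $\G=K\times\langle t\rangle$. Property (L) comes from $K$,
property (R) from Lemma \ref{hyp}(i), and (Z) holds with $\mathcal Z=\{t\}$. For
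(D), write $a=\a t^k$ and $b=\b t^k$ with $\a\neq\b$. If $\a$ and $\b$ do not
commute, use Lemma \ref{hyp}(ii). If they commute, then
$a^{-j}b^j=(\a^{-1}\b)^j$ and Lemma \ref{hyp}(i) applies.\smallskip

From now on $\G$ is of free or twist type, and its vertex stabilizers satisfy
(D), (L), (R) and (Z). Fix a vertex $o$ of $T$, and a representative in each
orbit of vertices and of edges. We write $\ol x$ for the representative of the
orbit of $x$. The {\sl size} of a vertex or an edge is
$$\|x\|=\min\{|g|\ :\ x=g\ol x\}.$$
The size of a segment is the largest size of its vertices and edges. When $n$
has been fixed, {\sl small} means of size $\lesssim n$.

Clearly $\|gx\|\le|g|+\|x\|$. If $x=s_1\cdots s_l\ol x$ with generators $s_i$,
then the segment from $o$ to $x$ is covered by the segments
$s_1\cdots s_{i-1}[o,s_io]$ and $s_1\cdots s_l[o,\ol x]$. Therefore
\begin{equation}\label{size}
d_T(o,x)\lesssim\|x\|,\qquad \|[x,y]\|\lesssim\|x\|+\|y\|.
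\end{equation}
In particular an elliptic element $u$ fixes a vertex of size $\lesssim|u|$,
because it fixes a vertex of $[o,uo]$.

To {\sl localize} at a small vertex $x=g\ol x$ means to conjugate by the short
element $g$, so as to have $x=\ol x$. This changes lengths and sizes by $O(n)$.
After it, lengths in $\G_x$ and in $\G$ are comparable, with constants
independent of $x$.

A {\sl rung} is an edge in the free type, and an oriented segment of length 2
with white midpoint in the twist type. Every segment of length 3 contains a
rung. The pointwise stabilizer of a rung $\s$ is generated by an element $t_\s$
of height 1; in the twist type this is the element $t_w$ of the midpoint. In
particular no non-trivial element of $K$ fixes a rung. Each $t_\s$ is conjugate,
by an element of length at most $\|\s\|$, to a member of a fixed finite set.
Hence
\begin{equation}\label{powers}
|t_\s^j|\lesssim\|\s\|+|j|.
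\end{equation}

\begin{lem}\label{white}
In the twist type, let $w=\ol w$ be a white vertex, $e$ an edge at $w$ and
$\a\in K_w$. Then $|\g_e^p|\lesssim\|e\|+|p|$ for all $p$, and
$|\a\g_e^p|\lesssim\|e\|+\|\a e\|$ for some $p$.
\end{lem}

\noindent{\sl Proof of Lemma \ref{white}.} Choose once and for all a translate
$e_0$ of $\ol e$ which is incident to $w$. Then $e=ge_0$ with
$|g|\lesssim\|e\|$, and $g$ fixes the white endpoint $w$. Since $t_w$ fixes
$e_0$, we get $e=\b e_0$ with $\b\in K_w$ and $|\b|\lesssim\|e\|$. The first
claim follows, as $\g_e=\b\g_{e_0}^{\pm1}\b^{-1}$. In the same way
$\a e=\b'e_0$ with $\b'\in K_w$ and $|\b'|\lesssim\|\a e\|$. Thus
$\b'\b^{-1}\in\a K_e$, which is the second claim.\hfill$\square$

\begin{lem}\label{rung}
For every rung $\s$ and every $g\in\G$ one has
$|g|\lesssim\|\s\|+\|g\s\|+|h(g)|$.
\end{lem}

\noindent{\sl Proof of Lemma \ref{rung}.} Let $n$ be the right hand side. In the
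free type, multiplying $g$ on both sides by short elements, we may suppose that
$\s=g\s=\ol\s$. Then $g=t_\s^{h(g)}$ is short.

In the twist type we may suppose in the same way that $\s$ and $g\s$ have the
same midpoint $w=\ol w$. Write $g=\a t_w^{h(g)}$ with $\a\in K_w$, and let $e,e'$
be the edges of $\s$. By Lemma \ref{white}, $\g_e$ and $\g_{e'}$ are short, and
so are $\a\g_e^p$ and $\a\g_{e'}^q$ for some $p,q$. Hence $\g_e^{-p}\g_{e'}^q$ is
short. The elements $\g_e$ and $\g_{e'}$ do not commute, so Lemma
\ref{hyp}(ii) in $K_w$ gives $|p|\lesssim n$. Then $\g_e^p$, $\a$ and $g$ are
short.\hfill$\square$

\begin{lem}\label{divergence}
The group $\G$ satisfies {\rm(D)}.
\end{lem}

\noindent{\sl Proof of Lemma \ref{divergence}.} Put $f=a^{-j}b^j$ and
$n=|f|+|a|+|b|$. Replacing $a,b$ by their inverses if necessary, suppose $j>0$.
Let $\ell_a,\ell_b$ be the translation lengths of $a,b$ in $T$. They are integers
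and are $\lesssim n$. We have
$$d_T(o,a^jo)=j\ell_a+O(n),\quad d_T(o,b^jo)=j\ell_b+O(n),\quad
d_T(a^jo,b^jo)\lesssim n.$$
If $\ell_a\ne\ell_b$ this gives $j\lesssim n$.

Suppose $\ell_a=\ell_b=\ell>0$. Then the axes of $a$ and $b$ have in common a
segment of length at least $j\ell-O(n)$, along which both elements translate in
the same direction. If this length were at least $\ell+3$, there would be a rung
$\s$ with $a\s=b\s$. Then $a^{-1}b\in K$ would fix $\s$, so that $a=b$. Hence
$j\lesssim n$.

Suppose now that $a$ and $b$ are elliptic. Each of them fixes a small vertex, and
the segment joining these two vertices is small. If $\Fix(a)$ and $\Fix(b)$ meet,
they meet on this segment. We then localize at a common fixed vertex and use (D)
in its stabilizer.

Otherwise let $[x,y]$ be the shortest segment from $\Fix(a)$ to $\Fix(b)$. It is
small and $a$ does not fix its first edge. By (\ref{size}) the segment
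$a^{-j}[x,y]=[x,fy]$ is small as well. The roles of $(a,x)$ and $(b,y)$ can be
exchanged, so there are two cases.

{\sl The tree is of free type, or $x$ and $y$ are both black.} Then $[x,y]$
begins with a rung $\s$. The element $a'=t_\s^{h(a)}$ is short by
(\ref{powers}), lies in $\G_x$, and is different from $a$. The element
$a^{-j}a'^j$ has height 0 and maps $\s$ to the small rung $a^{-j}\s$. So it is
short, by Lemma \ref{rung}. Localizing at $x$ and applying (D) in $\G_x$ to $a$
and $a'$, we get $j\lesssim n$.

{\sl The vertex $x$ is white.} Localize at $x$. Let $e$ be the first edge of
$[x,y]$ and write $a=\a t_x^k$ with $\a\in K_x$. Then $\a$ is short and does not
fix $e$, so it does not commute with $\g_e$. The edge $\a^{-j}e=a^{-j}e$ is
small. By Lemma \ref{white}, $\g_e$ is short and so is $\a^{-j}\g_e^p$ for some
$p$. Lemma \ref{hyp}(ii) in $K_x$ gives $j\lesssim n$.\hfill$\square$\smallskip

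As explained above, (U) now holds in $\G$. We turn to fixed subtrees.

\begin{lem}\label{elliptic}
There is a finite set $\mathcal R$ of elements of height $1$ such that, for every
elliptic element $u$:
\begin{enumerate}
\item[(i)] if $u$ fixes a rung, then $u=ga^{h(u)}g^{-1}$ with $a\in\mathcal R$
and $|g|\lesssim|u|$;
\item[(ii)] if $u$ fixes no rung, then $\Fix(u)$ is bounded and all its vertices
have size $\lesssim|u|$.
\end{enumerate}
\end{lem}

\noindent{\sl Proof of Lemma \ref{elliptic}.} Put $n=|u|$ and let $x$ be a small
vertex fixed by $u$.

In the free type, (ii) is clear since then $\Fix(u)=\{x\}$. In case (i), $u$
fixes an edge at $x$. Localize at $x$. Then $u$ is conjugate in $\G_x$ to
$t_e^{h(u)}$, where $e$ belongs to a fixed finite set of representatives of the
$\G_x$-orbits of edges at $x$. We conclude by (L) in $\G_x$.

In the twist type, call a white vertex $w$ {\sl central} if
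$u\in\langle t_w\rangle$. The rungs fixed by $u$ are those whose midpoint is
central. We claim that if $y\in\Fix(u)$ is small and not central, then every
edge $e$ at $y$ which is fixed by $u$ is small. This is clear if $y$ is black,
by finiteness of the valence. If $y$ is white, localize at $y$ and write
$u=\a t_y^k$ with $1\ne\a\in K_y$. Then $\a$ is conjugate in $K_y$ to
$\g_{e_0}^p$, with $e_0$ in a fixed finite set of edges at $y$, and
$|p|\lesssim n$ by Lemma \ref{hyp}(i). By (L) in $K_y$ we have
$\a=\b\g_{e_0}^p\b^{-1}$ with $\b$ short. As $\a$ fixes at most one edge at $y$,
it follows that $e=\b e_0$. The claim is proved.

A segment fixed by $u$ which has no central vertex in its interior has length at
most 2. If there is no central vertex, $\Fix(u)$ is thus contained in the ball of
radius 2 about $x$, and two applications of the claim give (ii). Otherwise a
central vertex $w$ nearest to $x$ is at distance at most 2, and it is small for
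the same reason. Since $u=t_w^{h(u)}$, this gives (i).\hfill$\square$\smallskip

We can now prove (L). Let $u=cvc^{-1}$ and $n=|u|+|v|$.

Suppose first that $u$ and $v$ are hyperbolic on $T$. The small segment
$[o,v^3o]$ contains three periods of the axis of $v$, and so it contains a rung
$\s$ of this axis. Multiplying $c$ on the left by a power of $u$, we may suppose
that $c\s\subset[o,u^3o]$. So $c\s$ is small too. Put $a=t_\s$ and $j=h(c)$, and
write $c=c_0a^j$. Then $h(c_0)=0$ and $c_0\s=c\s$, so $c_0$ is short by Lemma
\ref{rung}. If $a$ commutes with $v$, then $c_0$ conjugates $v$ to $u$. Otherwise
$b=vav^{-1}$ is different from $a$. The elements $a$, $b$ and
$$a^jb^{-j}=(a^jva^{-j})v^{-1}=c_0^{-1}uc_0v^{-1}$$
are short. By (D), $|j|\lesssim n$, and $c$ is short by (\ref{powers}).

Suppose that $u$, and hence $v$, fixes a rung. We may assume $u\ne1$, so that
$k=h(u)=h(v)$ is not zero. By Lemma \ref{elliptic}, $u$ and $v$ are conjugate by
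short elements to $a^k$ and $b^k$, with $a,b\in\mathcal R$. By (U), $a$ and $b$
are conjugate. A conjugating element can be chosen once and for all for each
such pair in $\mathcal R$.

Suppose finally that $u$ and $v$ are elliptic and fix no rung. Let $y$ be a vertex
fixed by $v$. By Lemma \ref{elliptic} both $y$ and $cy$ are small, so
$y=g\ol y$ and $cy=g'\ol y$ with $g,g'$ short. The short elements $g^{-1}vg$ and
$g'^{-1}ug'$ of $\G_{\ol y}$ are conjugate by $g'^{-1}cg\in\G_{\ol y}$. We
conclude by (L) in $\G_{\ol y}$.\smallskip

For (R), put $n=|s^k|$ and note that $|h(s)|\le n$. If $s$ is hyperbolic on $T$,
the small segment $[o,s^{4k}o]$ contains four periods of its axis. So it contains
a rung $\s$ together with $s\s$, and $s$ is short by Lemma \ref{rung}. If $s^k$
fixes a rung, then $s^k=ga^{kh(s)}g^{-1}$ as in Lemma \ref{elliptic}, and
$s=ga^{h(s)}g^{-1}$ by (U). In the remaining case $s$ fixes a vertex $x$, which
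is small by Lemma \ref{elliptic}(ii) applied to $s^k$. We localize at $x$ and use
(R) in $\G_x$.\smallskip

For (Z), let $\mathcal Z$ be the union of $\mathcal R$ and of the finite sets
given by (Z) in the stabilizers of the representative vertices. If $z$ is
hyperbolic on $T$, then $Z_K(z)$ acts on the axis of $z$ by translations. This
action is faithful because the axis contains a rung, so $Z_K(z)$ is cyclic. If $z$
fixes a rung, it is conjugate to a power of an element of $\mathcal R$. Otherwise
$Z_\G(z)$ preserves the bounded subtree $\Fix(z)$, and so fixes one of its
vertices $x$. Then $Z_K(z)=Z_{K_x}(z)$, and (Z) in $\G_x$ applies. This completes
the induction.\hfill$\square$

\section{Proof of the main result}

Let $G$ be a suspension with fibre $K$, and let $\phi(x)=t^{-1}xt$. We say that
$G$ has {\sl polynomial growth} if, for every $x\in K$, the length of the
conjugacy class of $\phi^j(x)$ in $K$ is bounded by a polynomial in $j\geq 0$. In
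a hyperbolic group this length differs from the stable length by a bounded
amount. Consequently polynomial growth is unaffected by passing to a subgroup or
an overgroup of finite index compatible with the height, and it is inherited by
suspensions of quasiconvex subgroups of $K$.

When $K$ is virtually torsion-free, we fix a torsion-free characteristic subgroup
$K_0$ of finite index in $K$. The subgroup $K_0\rtimes\langle t^m\rangle$ is
normal in $G$ whenever $\phi^m$ acts trivially on $K/K_0$.

The first step is the reduction indicated in \cite{brs2} for free-by-cyclic
groups.

\begin{lem}\label{reduction}
It suffices to prove Theorem \ref{main} for suspensions of polynomial growth.
\end{lem}

\noindent{\sl Proof.} We use two known results.

Dahmani and Krishna \cite{dk} proved that a suspension of a torsion-free
hyperbolic group is hyperbolic relative to the suspensions of the maximal
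polynomially growing subgroups of its fibre. These subgroups are quasiconvex in
the fibre, fall into finitely many conjugacy classes, and are canonically
determined by the outer class of the automorphism. For free fibres see also
\cite{dl,ghosh}.

Antol\'\i n and Sale \cite{as} proved that a finitely generated group has linear
conjugator length if it is hyperbolic relative to finitely many subgroups with
linear conjugator length.

Apply the first result to a normal subgroup $G_0=K_0\rtimes\langle t^m\rangle$ of
$G$. Discarding trivial polynomially growing subgroups, the peripheral subgroups
are the normalizers in $G_0$ of the maximal ones. Conjugation by an element of
$G$ induces an outer automorphism of $K_0$ which commutes with the class of
$\phi^m$. So it permutes the peripheral subgroups of $G_0$. Relative
hyperbolicity is a quasi-isometry invariant property of the family of peripheral
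cosets \cite[Theorems 1.11 and 5.1]{ds}. Hence $G$ is hyperbolic relative to the
normalizers in $G$ of these subgroups, one being taken in each conjugacy class.
Each normalizer contains a peripheral subgroup of $G_0$ with finite index. So,
after rescaling the height, it is a suspension of polynomial growth with
virtually torsion-free fibre. The second result concludes.\hfill$\square$\medskip

For a suspension $\G$ and $m\ge1$, let $\G^{(m)}=h^{-1}(m\Z)$, with height $h/m$.
If $\G$ is tame then so is $\G^{(m)}$, with the same trees. The next lemma
collects known structure results. Cyclic hierarchies of this kind were used by
Macura \cite{macura} for free fibres, and in \cite{aghk} for free products.

\begin{lem}\label{structure}
If $\G$ has torsion-free fibre and polynomial growth, then $\G^{(m)}$ is tame for
some $m$.
\end{lem}

\noindent{\sl Proof.} We argue by induction on the minimal number of generators
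of $K$. If $K$ is cyclic, $\G^{(2)}$ is a product.

Suppose that $K$ has infinitely many ends. A polynomially growing outer
automorphism of such a group has a power which preserves a non-trivial splitting
with trivial edge groups (see \cite{aghk}). We recall the reason. Choose a
periodic proper free factor system which contains the one-ended Grushko factors
and is maximal with these properties. A power of $\phi$ is irreducible relative
to it, and so has a train track representative \cite{bh92,fm}. A stretch factor
greater than 1 would produce a conjugacy class of exponential growth. So the
representative is an isometry of the tree.

Thus some $\G^{(m)}$ acts on the Bass--Serre tree $T$ of such a splitting,
extending the action of $K$. Enlarging $m$, we may suppose that it acts trivially
on the graph $K\backslash T$. Then each edge stabilizer is generated by an
element of height $m$. Each vertex stabilizer is a suspension of polynomial
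growth whose fibre is a proper free factor of $K$. This fibre needs fewer
generators, by Grushko's theorem. By induction, after enlarging $m$ again, all
vertex stabilizers are tame, and $\G^{(m)}$ is of free type.

Suppose that $K$ is one-ended. Its canonical JSJ splitting is invariant under all
automorphisms and has infinite cyclic edge groups. Its vertex groups are cyclic,
rigid, or groups of compact surfaces; for a closed surface group the splitting is
trivial. A power of $\phi$ acts trivially on the underlying graph, acts by inner
automorphisms on the rigid vertex groups, and acts by mapping classes on the
surfaces \cite{bowditch,levitt}. The vertex groups are quasiconvex, so polynomial
growth rules out pseudo-Anosov components. By the Nielsen--Thurston
classification \cite{thurston}, a further power is supported on a neighbourhood
of a multicurve in each surface. Refine the splitting along these curves. For
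some $m$ we obtain a $\G^{(m)}$-tree $T'$, in which $K$ has infinite cyclic edge
stabilizers, and in which each non-cyclic vertex stabilizer of $K$ is centralized
by an element of height $m$.

If $K$ fixes a vertex of $T'$, then $\G^{(m)}$ is a product. Otherwise let $T$ be
the tree of cylinders of $T'$ \cite{gl}. A cylinder is a maximal subtree whose
edges have commensurable stabilizers in $K$. The black vertices of $T$ are the
cylinders, the white ones are the vertices of $T'$ which lie in at least two
cylinders, and edges record inclusion. The group $\G^{(m)}$ acts on $T$. In $K$,
black vertices have maximal cyclic stabilizers, white vertices have
non-elementary stabilizers, and edges have infinite cyclic stabilizers. Distinct
edges at a white vertex lead to distinct cylinders, so their stabilizers in $K$
meet trivially.

Let $w$ be white and let $t_w$ be an element of height $m$ which centralizes
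$K_w$. It fixes $w$, the only vertex fixed by $K_w$, and it fixes all the edges at
$w$. For each black neighbour $x$ of $w$, it normalizes the infinite cyclic group
$K_x$ and centralizes a non-trivial subgroup of it, so it centralizes $K_x$. All
vertex stabilizers are therefore products, and $\G^{(m)}$ is of twist
type.\hfill$\square$\medskip

\noindent{\bf Proof of Theorem \ref{main}.} By Lemma \ref{reduction} we may
suppose that $G=K\rtimes_\phi\Z$ has polynomial growth. Apply Lemma
\ref{structure} to $K_0\rtimes\langle t\rangle$. For a suitable $m$ the subgroup
$H=K_0\rtimes\langle t^m\rangle$ is tame, normal and of finite index in $G$. By
Theorem \ref{tame} it satisfies (L), (U), (R) and (C). Lemma \ref{extension} then
gives the linear bound for pairs of conjugate elements of infinite order, and
Lemma \ref{torsion} gives it for pairs of finite order.\hfill$\square$\medskip

\noindent{\bf Proof of Theorems \ref{free}, \ref{decision} and \ref{topo}.} The
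word problem in $G=K\rtimes_\phi\Z$ is solvable. To decide whether $u$ and $v$
are conjugate it suffices to test the finitely many elements of length at most
$C(|u|+|v|+1)$. This proves Theorem \ref{decision}(i). When $K$ is free the word
problem in $G$ is solvable in polynomial time \cite{schleimer}, and Theorem
\ref{free} follows.

For $g,x\in K$ we have $g^{-1}(tx)g=t\,\phi(g)^{-1}xg$. If $tx$ and $ty$ are
conjugate in $G$, they are conjugate by an element of $K$, since the conjugating
element may be multiplied by a power of $tx$. So (ii) reduces to (i).

Two elements $x,y\in K$ are conjugate in $G$ by an element of height $\pm k$
exactly when $y$ is conjugate in $K$ to one of $\phi^{\pm k}(x)$. As
$|h(c)|\le|c|$, this gives (iii) and the bound on $k$.

Finally, join the base points of two freely homotopic loops of $M$ to a fixed
vertex by paths of bounded length. The loops then represent conjugate elements of
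length $\lesssim n$. Any conjugating element is realized by the track of the base
point in some free homotopy, so Theorem \ref{topo} follows from Theorem
\ref{main}.\hfill$\square$

\begin{thebibliography}{99}

\bibitem{aghk} N. Andrew, Y. Guerch, S. Hughes and M. Kudlinska, {\sl Homology
growth of polynomially growing mapping tori}, arXiv:2305.10410.

\bibitem{as} Y. Antol\'\i n and A. Sale, {\sl Permute and conjugate: the
conjugacy problem in relatively hyperbolic groups}, Bull. Lond. Math. Soc. 48
(2016).

\bibitem{bd} J. Behrstock and C. Dru\c tu, {\sl Divergence, thick groups, and
short conjugators}, Illinois J. Math. 58 (2014).

\bibitem{bh92} M. Bestvina and M. Handel, {\sl Train tracks and automorphisms of
free groups}, Ann. of Math. 135 (1992).

\bibitem{bmmv} O. Bogopolski, A. Martino, O. Maslakova and E. Ventura, {\sl The
conjugacy problem is solvable in free-by-cyclic groups}, Bull. London Math. Soc.
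38 (2006).

\bibitem{bmv} O. Bogopolski, A. Martino and E. Ventura, {\sl Orbit decidability
and the conjugacy problem for some extensions of groups}, Trans. Amer. Math. Soc.
362 (2010).

\bibitem{bowditch} B. H. Bowditch, {\sl Cut points and canonical splittings of
hyperbolic groups}, Acta Math. 180 (1998).

\bibitem{bg} M. R. Bridson and D. Groves, {\sl The quadratic isoperimetric
inequality for mapping tori of free group automorphisms}, Mem. Amer. Math. Soc.
203 (2010).

\bibitem{bh} M. R. Bridson and A. Haefliger, {\sl Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem{brs1} M. R. Bridson, T. R. Riley and A. W. Sale, {\sl Conjugacy in a
family of free-by-cyclic groups}, preprint, 2025.

\bibitem{brs2} M. R. Bridson, T. R. Riley and A. W. Sale, {\sl Conjugator length
in finitely presented groups}, arXiv:2607.20401.

\bibitem{cm} D. J. Collins and C. F. Miller III, {\sl The conjugacy problem and
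subgroups of finite index}, Proc. London Math. Soc. 34 (1977).

\bibitem{cdp} M. Coornaert, T. Delzant and A. Papadopoulos, {\sl G\'eom\'etrie et
th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{dk} F. Dahmani and Suraj Krishna M S, {\sl Relative hyperbolicity of
hyperbolic-by-cyclic groups}, Groups Geom. Dyn. 17 (2023).

\bibitem{dl} F. Dahmani and R. Li, {\sl Relative hyperbolicity for automorphisms
of free products and free groups}, J. Topol. Anal. 14 (2022).

\bibitem{delzant} T. Delzant, {\sl Sous-groupes distingu\'es et quotients des
groupes hyperboliques}, Duke Math. J. 83 (1996).

\bibitem{ds} C. Dru\c tu and M. Sapir, {\sl Tree-graded spaces and asymptotic
cones of groups}, with an appendix by D. Osin and M. Sapir, Topology 44 (2005).

\bibitem{fm} S. Francaviglia and A. Martino, {\sl Stretching factors, metrics and
train tracks for free products}, Illinois J. Math. 59 (2015).

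\bibitem{ghosh} P. Ghosh, {\sl Relative hyperbolicity of free-by-cyclic
extensions}, Compos. Math. 159 (2023).

\bibitem{gl} V. Guirardel and G. Levitt, {\sl Trees of cylinders and canonical
splittings}, Geom. Topol. 15 (2011).

\bibitem{levitt} G. Levitt, {\sl Automorphisms of hyperbolic groups and graphs of
groups}, Geom. Dedicata 114 (2005).

\bibitem{lys} I. G. Lys\"enok, {\sl On some algorithmic properties of hyperbolic
groups}, Izv. Akad. Nauk SSSR Ser. Mat. 53 (1989).

\bibitem{macura} N. Macura, {\sl Detour functions and quasi-isometries}, Q. J.
Math. 53 (2002).

\bibitem{martino} A. Martino, {\sl The conjugacy problem in cyclic extensions of
one-ended hyperbolic groups}, arXiv:2608.08595.

\bibitem{mitra} M. Mitra, {\sl Cannon--Thurston maps for hyperbolic group
extensions}, Topology 37 (1998).

\bibitem{neumann} W. D. Neumann, {\sl The fixed group of an automorphism of a
word hyperbolic group is rational}, Invent. Math. 110 (1992).

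\bibitem{preaux} J.-P. Pr\'eaux, {\sl Conjugacy problem in groups of non-oriented
geometrizable 3-manifolds}, arXiv preprint, December 2005.

\bibitem{schleimer} S. Schleimer, {\sl Polynomial-time word problems}, Comment.
Math. Helv. 83 (2008).

\bibitem{thurston} W. P. Thurston, {\sl On the geometry and dynamics of
diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

\end{thebibliography}

\end{document}
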